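# Harmonic approximation and partial regularity up to the critical growth exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bärlin, Gmeineder, Irving and Kristensen proved a direct $\mathcal A$-harmonic approximation theorem for integrands of $p$-growth. We improve its rate and extend it to integrands with $p$-coercivity and $q$-growth, beyond the usual barrier $q\le p+1$. For convex integrands we obtain harmonic approximation and partial regularity of minimizers when $1/p-1/q\le 1/(n-1)$. This condition is optimal: when it fails, a minimizer can be unbounded on every open set. For quasiconvex integrands we obtain harmonic approximation of the gradient, and partial regularity of relaxed minimizers, for $1<p\le q\le np/(n-1)$. The same proof covers Orlicz growth without the $\nabla_2$-condition.

## 1. Introduction

Throughout, $n\ge2$, $N\ge1$, $n'=n/(n-1)$, $\Omega\subset\mathbb R^n$ is open and bounded, and $F\in C^2(\mathbb R^{N\times n})$. We write $\langle f\rangle_B$ for the mean of $f$ over $B$, and
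$$V_p(z)=(1+|z|^2)^{p/2}-1,\qquad F_A(z)=F(A+z)-F(A)-F'(A)\cdot z .$$
A map $h$ is *$\mathcal A$-harmonic* if $\operatorname{div}(\mathcal A\nabla h)=0$. A map is *partially regular* if it is $C^{1,\alpha}_{\rm loc}$, for every $\alpha<1$, on an open set of full measure.

### 1.1 Known results

The main theorem of [1] is the following. Let $1<p<\infty$, let $F$ be strongly rank-one convex with $|F(z)|\le L(1+|z|^p)$, and let $u\in W^{1,p}$ solve $\operatorname{div}F'(\nabla u)=0$. Let $a$ be affine with gradient $A$, $|A|\le M$. Let $h$ be the $F''(A)$-harmonic map on $B_r$ with boundary values $u-a$. Then
$$\Big\langle V_p\Big(\frac{u-a-h}{r}\Big)\Big\rangle_{B_r}\le C\,H(t),\tag{1}$$
where $t=\langle V_p(\nabla u-A)\rangle_{B_r}$ and $H(t)=o(t)$ as $t\to0$. The proof gives at best $H(t)=t\,\omega(\sqrt t)^{1/n}$, where $\omega$ is a local modulus of continuity of $F''$.

Other approximation lemmas appear in [5, 6, 7]. They are normally applied through the Euler–Lagrange system. If $F$ has $q$-growth, the stress $F'(z)$ may be of size $|z|^{q-1}$, which $V_p$ controls only when $q\le p+1$. To my knowledge, the best general partial regularity results beyond standard growth are these.

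* **Quasiconvex integrands.** Gmeineder and Kristensen [13], improving Schmidt [18], treat relaxed minimizers for $1\le p\le q<\min\{n'p,\ p+1\}$.
* **Convex integrands.** Assuming in addition two-sided growth bounds on $F''$, Bildhauer and Fuchs [3] allow $q/p<1+2/n$. Schäffner [17] allows $q/p<1+2/(n-1)$ for $p\ge2$, $n\ge3$.
* **Orlicz growth.** Irving [15] treats growth functions in $\Delta_2\cap\nabla_2$ and records the removal of $\nabla_2$ as an open problem. Growth close to linear is covered by [13, 19].

### 1.2 New results

Given $M>0$, choose $L_M$ and a continuous, concave, nondecreasing $\omega$ with $\omega(0)=0$ and $\omega=1$ on $[1,\infty)$, such that
$$|F''(A+z)-F''(A)|\le L_M\,\omega(|z|)\qquad\text{for }|A|\le M,\ |z|\le1.$$
Put
$$H(t)=t\,\omega(\sqrt t)^{2/(n+1)},$$
$$\mathcal E(u,A;B)=\big\langle V_p(\nabla u-A)+\mathbf 1_{\{|\nabla u-A|>1\}}|F'(\nabla u)-F'(A)|\big\rangle_B .$$

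**Theorem 1 (extremals, no growth condition).** *Let $1<p<\infty$, and let $F''(A)$ satisfy the strict Legendre–Hadamard condition for $|A|\le M$. Let $u\in W^{1,p}(B_r;\mathbb R^N)$ be such that $F'(\nabla u)$ is integrable and divergence free in $B_r$. Then, for $a$ and $h$ as above, (1) holds with this $H$, with $t=\mathcal E(u,A;B_r)$, and with $C=C(n,N,p,M,F)$.*

If $F$ is rank-one convex with $q$-growth, then $|F'(z)|\le C(1+|z|^{q-1})$. For $q\le p+1$ it follows that $\mathcal E\le C\langle V_p(\nabla u-A)\rangle_{B_r}$. So Theorem 1 contains the theorem of [1], with a better rate.

The principal results are the next three, which pass the barrier $q\le p+1$. First let $1<p\le q<\infty$ and assume

**(C)** $F''(z)$ is positive definite for every $z$, and $L^{-1}|z|^p-L\le F(z)\le L(1+|z|^q)$.

A *local minimizer* is a map $u\in W^{1,1}_{\rm loc}$ with $F(\nabla u)\in L^1_{\rm loc}$ whose energy cannot be lowered by a compactly supported $W^{1,1}$ perturbation.

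**Theorem 2 (convex integrands, optimal range).**

*(a) Assume (C) and*
$$\frac1p-\frac1q\le\frac1{n-1}.\tag{2}$$
*Let $u$ be a local minimizer. If $B_{2r}\Subset\Omega$, $|A|\le M$ and $t=\langle V_p(\nabla u-A)\rangle_{B_{2r}}\le1$, then (1) holds with this $t$ and the above $H$. Moreover, $u$ is partially regular.*

*(b) If (2) fails, then for every $N\ge1$ there are $F\in C^\infty$ satisfying (C) and a local minimizer that is essentially unbounded on every nonempty open subset of its domain.*

Condition (2) reads $q/p\le1+q/(n-1)$. It is no restriction when $p\ge n-1$. Hirsch and Schäffner [14] obtained local boundedness of scalar minimizers under the same condition.

We turn to quasiconvex integrands. A *gauge* is a convex function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(t)\simeq t^2$ on $[0,1]$ and $\Phi(2t)\le C\Phi(t)$. We write $\Phi(z)=\Phi(|z|)$. We say that $\Phi\in\nabla_2$ if, for some $p_0>1$, we have $\Phi(st)\le Cs^{p_0}\Phi(t)$ for all $0\le s\le1$ and $t\ge0$. Assume:

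**(Q1)** $|F(z)|\le L(1+\Phi(z)^\kappa)$, where either $1\le\kappa<n'$, or $\kappa=n'$ and $\Phi\in\nabla_2$.

**(Q2)** For every $M$ there is $\ell_M>0$ such that $\int F_A(\nabla\varphi)\ge\ell_M\int\Phi(\nabla\varphi)$ for all $|A|\le M$ and $\varphi\in C_c^\infty(\mathbb R^n;\mathbb R^N)$.

The integrand need not be bounded below. Let $\Theta=\Phi+\Phi^\kappa$, which is again a gauge. Let $X(U)$ be the set of $u\in W^{1,1}(U;\mathbb R^N)$ with $\Theta(\nabla u)\in L^1(U)$, and let $X_c(U)$ consist of its compactly supported elements. The *minimality defect* is
$$\operatorname{def}_\Lambda(u;B)=\sup\big\{\langle F(\nabla u)-F(\nabla u+\nabla\varphi)\rangle_B:\ \varphi\in X_c(B),\ \langle\Phi(\nabla\varphi)\rangle_B\le\Lambda\big\}.$$

**Theorem 3 (approximation of the gradient).** *Assume (Q1) and (Q2). For every $M$ there is $C_M$ such that for every $\varepsilon>0$ there is $\delta\in(0,1)$ with the following property. Suppose $u\in X(B_r)$, $|A|\le M$, $0<t\le\delta$, and*
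$$\langle\Phi(\nabla u-A)\rangle_{B_r}\le t,\qquad \operatorname{def}_1(u;B_r)\le\delta t .$$
*Then there is an $F''(A)$-harmonic map $h$ on $B_{r/2}$ with*
$$\sup_{B_{r/2}}\big(|\nabla h|+r|\nabla^2h|\big)\le C_M\sqrt t,\qquad \langle\Phi(\nabla u-A-\nabla h)\rangle_{B_{r/2}}\le\varepsilon t .$$

No bound on $\int\Theta(\nabla u)$ or on the stress is assumed.

Call $u$ a *relaxed local minimizer* if every point of $\Omega$ has an open neighbourhood $U$ and a sequence $u_j\in X(U)$ with
$$u_j\to u\text{ in }L^1(U),\qquad \sup_j\int_U\Phi(\nabla u_j)<\infty,\qquad \operatorname{def}_\Lambda(u_j;B)\to0\tag{3}$$
for all $\Lambda>0$ and all balls $B\Subset U$.

**Theorem 4.** *Under (Q1) and (Q2), every relaxed local minimizer is partially regular. If $F\in C^\infty$, it is $C^\infty$ on an open set of full measure.*

There are two main special cases.

**$(p,q)$-growth.** Take $\Phi=V_p$ and $\kappa=q/p$. Theorem 4 then covers
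$$1<p\le q\le\frac{np}{n-1}\qquad\text{and}\qquad 1=p\le q<\frac n{n-1}.$$
This removes the condition $q<p+1$ from [13] and adds the endpoint for $p>1$. In the plane, the range $q<p+1$ becomes $q\le2p$.

The strong quasiconvexity assumed in [13] implies (Q2), because $(V_p)_A\ge c_MV_p$. The local minimizers of [13] satisfy (3) with $u_j$ a recovery sequence. Indeed, if the defect did not tend to zero, a subsequence of the improving perturbations would converge weakly (weakly* in $BV$ if $p=1$). Its limit would be a compactly supported perturbation that lowers the relaxed energy.

Relaxed minimizers exist in the whole range. By (Q2) at $A=0$, any minimizing sequence in $u_0+X_c(\Omega)$, with $u_0\in X_c(\mathbb R^n)$, has a subsequence satisfying (3).

**Orlicz growth.** Take $\kappa=1$ and $u_j=u$, with $\Phi$ the shifted growth function of [15]. Theorem 4 gives partial regularity under $\Delta_2$ alone. This answers Irving's question for first-order functionals.

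I do not claim that $q\le n'p$ is optimal in Theorem 4, and the case $p=1$, $q=n'$ is not covered. Theorem 3 is proved by compactness and gives no rate.

**Sources of the methods.** Section 3 refines the duality argument of [1, 12]. The cut-off in Section 4 follows [2, 14]; for the Euler–Lagrange system in the convex case compare [4]. The counterexample is modelled on the line singularities of Giaquinta [10] and Marcellini [16]. Mollification with variable radius and the choice of good spheres come from Fonseca and Malý [9], and blow-up for quasiconvex integrals from Evans [8]. The main additional ideas are to cut along many small spheres, which reaches the endpoint, and to obtain harmonicity by comparing energies, so that $F'$ is never evaluated at a large matrix.

## 2. Preliminaries

Let $\Phi$ be a gauge. Then $\Phi(z+w)\le C(\Phi(z)+\Phi(w))$, and $\Phi(t)\ge ct$ for $t\ge1$. If $\xi$ is constant and $t=\langle\Phi(f-\xi)\rangle_B$, Jensen's inequality gives
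$$\langle\Phi(f-\langle f\rangle_B)\rangle_B\le Ct,\qquad \langle|f-\xi|\rangle_B\le C(\sqrt t+t).\tag{4}$$

If $v$ has zero mean or zero trace on $B_r$, then
$$\langle\Phi(v/r)^{n'}\rangle_{B_r}^{1/n'}\le C\langle\Phi(\nabla v)\rangle_{B_r},\tag{5}$$
where $C$ depends only on the dimensions and the doubling constant (cf. [1, 15]). Indeed, the Riesz potential bound and Jensen's inequality give this with exponent $1$ in place of $n'$. One then applies $W^{1,1}\subset L^{n'}$ to $\Phi(|v|/r)$, using $\Phi'(a)b\le\Phi(a+b)$.

If $\Phi\in\nabla_2$, the Hardy–Littlewood maximal operator satisfies $\int\Phi(\mathcal Mf)\le C\int\Phi(f)$.

We use the following standard facts for a constant symmetric Legendre–Hadamard form $\mathcal A$ on $B_1$ and $1<s<\infty$. See [11, Chapter 10] and [1, Lemma 2.4 and Appendix].

* The problem $\operatorname{div}\mathcal A\nabla\psi=\operatorname{div}f$ has a unique solution in $W_0^{1,s}$, and $\|\nabla\psi\|_s\le C\|f\|_s$.
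* The solution of $-\operatorname{div}\mathcal A\nabla g=f$ with zero trace satisfies $\|g\|_{W^{2,s}}\le C\|f\|_s$.
* An $\mathcal A$-harmonic $h$ satisfies $\sup_{B_\theta}(|\nabla h|+|\nabla^2h|)\le C_\theta\|\nabla h\|_{L^1(B_1)}$ for $\theta<1$.

In particular, the $\mathcal A$-harmonic map $h\in v+W^{1,p}_0$ satisfies
$$\int V_p(\nabla v-\nabla h)\le C\int V_p(\nabla v).\tag{6}$$
For $p\ge2$, add the estimates with $s=2$ and $s=p$. For $p<2$, split $\nabla v$ into its parts on $\{|\nabla v|\le1\}$ and $\{|\nabla v|>1\}$, and use $s=2$ and $s=p$ respectively.

We also need the usual iteration, in a form suited to sequences. Let $u_j\to u$ in $L^1(U)$ with $\sup_j\int_U\Phi(\nabla u_j)<\infty$. For $B=B_r(x)\Subset U$ put
$$E(x,r)=\limsup_j\big\langle\Phi(\nabla u_j-\langle\nabla u_j\rangle_B)\big\rangle_B,\qquad S(x,r)=\limsup_j|\langle\nabla u_j\rangle_B| .$$
Let $U_0$ be the set of $x\in U$ such that, along some sequence $r_i\to0$, we have $E(x,r_i)\to0$ and $S(x,r_i)$ stays bounded.

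**Lemma 5.** *Suppose that for each $M$ there is $C_M$ such that, for each $\tau\in(0,\frac18)$, there is $\varepsilon_0>0$ with*
$$S(x,r)<M,\quad E(x,r)<\varepsilon_0\quad\Longrightarrow\quad E(x,\tau r)\le C_M\tau^2E(x,r).\tag{7}$$
*Then $U_0$ is open and $u\in C^{1,\alpha}_{\rm loc}(U_0)$ for all $\alpha<1$. Moreover, $E(y,r)$ and $S(y,r)$ are uniformly bounded for $y$ near a given point of $U_0$ and $r$ small.*

*Proof.* If $B_{r'}(y)\subset B_r(x)$ and $E(x,r)<1$, then (4) gives
$$E(y,r')\le C(r/r')^nE(x,r),\qquad S(y,r')\le S(x,r)+C(r/r')^n\sqrt{E(x,r)} .$$
Fix $x\in U_0$ and $\alpha\in(0,1)$. Let $M=2+\sup_iS(x,r_i)$, and choose $\tau$ with $C_M\tau^2\le\tau^{2\alpha}$.

Given $\varepsilon_1>0$, take $R=r_i/2$ with $i$ large. Then $E(y,R)\le\varepsilon_1$ and $S(y,R)\le M-1$ for all $y\in B_R(x)$. If $\varepsilon_1$ is small, induction on $l$ yields
$$E(y,\tau^lR)\le\tau^{2\alpha l}\varepsilon_1,\qquad S(y,\tau^lR)\le M-1+C\tau^{-n}\sqrt{\varepsilon_1}\sum_{i<l}\tau^{\alpha i}<M .$$
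So $B_R(x)\subset U_0$, and for $r\le R$ we have $S(y,r)\le C$ and $E(y,r)\le Cr^{2\alpha}$.

Apply Poincaré's inequality to $u_j$ and let $j\to\infty$. This gives
$$\inf_{a\text{ affine}}\langle|u-a|\rangle_{B_r(y)}\le Cr\sqrt{E(y,r)}\le Cr^{1+\alpha}.$$
Campanato's characterization of $C^{1,\alpha}$ finishes the proof. ∎

## 3. Proof of Theorem 1

Rescale to $r=1$. Put $v=u-a$, $\psi=v-h$ and $\mathcal A=F''(A)$. By (5) and (6),
$$\int V_p(\psi)^{n'}\le Ct^{n'} .\tag{8}$$
This proves the claim for $t=0$ and for $t\ge1$. Let $0<t<1$ and $\theta=\omega(\sqrt t)$. By concavity, $\sqrt t\le\theta\le1$ and $\omega(s)\le\theta(1+s/\sqrt t)$.

Solve $-\operatorname{div}\mathcal A\nabla g=\psi/|\psi|$ with zero trace, where the right side is $0$ on $\{\psi=0\}$. The $W^{2,s}$ estimate with $s>n$ gives $\|\nabla g\|_\infty\le C$. Since $F'(\nabla u)\in L^1$, the map $g$ is admissible in the Euler–Lagrange system. Therefore
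$$\int|\psi|=\int\mathcal A\nabla v\cdot\nabla g=\int\big(\mathcal A\nabla v-F_A'(\nabla v)\big)\cdot\nabla g .$$
The set $\{|\nabla v|>1\}$ contributes at most $Ct$. On its complement the integrand is at most $C\omega(|\nabla v|)|\nabla v|$. Hence
$$\int|\psi|\le Ct+C\theta\int_{\{|\nabla v|\le1\}}\Big(|\nabla v|+\frac{|\nabla v|^2}{\sqrt t}\Big)\le C\theta\sqrt t .$$

Let $b=\sqrt t\,\theta^{-(n-1)/(n+1)}$, so that $b\le1$. Splitting at $|\psi|=b$ and using (8), we get
$$\int V_p(\psi)\le Cb\int|\psi|+Cb^{-2/(n-1)}\int V_p(\psi)^{n'}\le Ct\,\theta^{2/(n+1)} .\qquad∎$$

## 4. Convex integrands

### 4.1 Proof of Theorem 2(a)

By increasing $q$ slightly if necessary, we may assume $q>p$. For $|A|\le M$, condition (C) gives
$$c_MV_p(z)\le F_A(z)\le C_MV_q(z).$$
For large $|z|$ this follows from the growth bounds and $p>1$. For bounded $|z|$ it follows from Taylor's formula.

The key step is a Caccioppoli inequality that also controls the stress.

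**Lemma 6.** *Let $u$ be a local minimizer and $B_{2r}\Subset\Omega$. Let $a$ be affine with gradient $A$, $|A|\le M$. Put $v=u-a$ and $e=\langle V_p(v/r)+V_p(\nabla v)\rangle_{B_{2r}}$. Then $F'(\nabla u)$ is integrable and divergence free in $B_r$, and*
$$\mathcal E(u,A;B_r)\le C\langle V_p(v/r)\rangle_{B_{2r}}+Ce^{q/p}.$$

*Proof.* Take $r=1$ and centre $0$, and put $G=F_A$.

*Choice of cut-off.* The function $f=(|v|-1)_+$ satisfies $\|f\|^p_{W^{1,p}(B_2)}\le Ce$. Hence there is a set $I\subset(1,\frac32)$ with $|I|\ge\frac14$ such that $\|f\|^p_{W^{1,p}(\partial B_\rho)}\le Ce$ for $\rho\in I$. By (2), the Sobolev inequality on spheres gives $\int_{\partial B_\rho}f^q\le Ce^{q/p}$ for these $\rho$. Since $V_q(v)\le C(V_p(v)+f^q)$,
$$J:=\int_{\{|x|\in I\}}V_q(v)\le C\int_{B_2}V_p(v)+Ce^{q/p}.$$

Let $\zeta(x)=|I\cap(|x|,2)|/|I|$, $m=\max\{2,q\}$ and $\eta=\zeta^m$. Thus $\eta=1$ on $B_1$ and $\eta=0$ outside $B_{3/2}$. Put $Z=-v\otimes\nabla\eta/\eta$ where $\eta>0$, and $Z=0$ elsewhere. We have $|\nabla\zeta|\le4\cdot\mathbf 1_I(|x|)$, and $V_q(\lambda z)\le C\lambda^mV_q(z)$ for $\lambda\ge1$. Therefore
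$$\int\eta\,G(2Z)\le CJ .$$

*First variation.* For $\varphi\in C_c^\infty(B_1)$ and $0<s<1$, compare $v$ with $v_s=v+s(\varphi-\eta v)$. Its gradient is
$$\nabla v_s=(1-s\eta)\nabla v+s\eta(Z+\nabla\varphi).$$
By convexity, the quotients $s^{-1}(G(\nabla v_s)-G(\nabla v))$ decrease as $s\downarrow0$. They are bounded above by the integrable function $\eta G(Z+\nabla\varphi)$. Put $\sigma=G'(\nabla v)$. Minimality and monotone convergence show that their limit is integrable and that
$$\int\eta\,\sigma\cdot(Z+\nabla\varphi-\nabla v)\ge0 .\tag{9}$$

Since $G\ge0$ is convex, $\sigma\cdot Y\le\sigma\cdot\nabla v+G(Y)$ for every matrix $Y$. Take $Y=2Z$, and $\varphi=0$ in (9). This gives
$$\int\eta\,\sigma\cdot\nabla v\le\int\eta\,G(2Z)\le CJ.$$
Next, $\sigma\cdot\nabla v\ge G(\nabla v)\ge cV_p(\nabla v)$. Taking the supremum over $|Y|\le1$ gives $|\sigma|\le\sigma\cdot\nabla v+C$. Hence $|\sigma|\le C\sigma\cdot\nabla v$ on $\{|\nabla v|>1\}$.

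This proves the estimate and shows that $\sigma\in L^1(B_1)$. Finally, by (9), the linear functional $\varphi\mapsto\int\sigma\cdot\nabla\varphi$ is bounded below, so it vanishes. ∎

Now let $t=\langle V_p(\nabla u-A)\rangle_{B_{2r}}\le1$. The map $u-a-h$ does not depend on the constant term of $a$, so we may assume $\langle u-a\rangle_{B_{2r}}=0$. Lemma 6 and (5) give $\mathcal E(u,A;B_r)\le Ct$. Theorem 1 then gives (1), because $H$ is increasing and doubling.

For partial regularity we verify (7) with $\Phi=V_p$ and $u_j=u$, on any $U\Subset\Omega$. Rescale to the ball $B_2(0)$ and take $A=\langle\nabla u\rangle_{B_2}$. By (4), (6) and the interior estimate,
$$\sup_{B_{1/2}}(|\nabla h|+|\nabla^2h|)\le C\sqrt t .$$
Let $b(x)=a(x)+h(0)+\nabla h(0)x$. For small $t$ we have $|\nabla b|\le M+1$. For $\tau<\frac18$, (1) and Taylor's formula give
$$\Big\langle V_p\Big(\frac{u-b}{2\tau}\Big)\Big\rangle_{B_{4\tau}}\le C\tau^2t+C_\tau H(t),\qquad \langle V_p(\nabla u-\nabla b)\rangle_{B_{4\tau}}\le C_\tau t .$$
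Lemma 6 and (4) now yield
$$E(0,2\tau)\le C\tau^2t+C_\tau\big(H(t)+t^{q/p}\big),$$
with $C$ independent of $\tau$. The last term is $o(t)$, so (7) holds. Every $L^p$-Lebesgue point of $\nabla u$ in $U$ lies in $U_0$, and Lemma 5 completes the proof. ∎

### 4.2 Proof of Theorem 2(b)

It suffices to treat $N=1$. For larger $N$, add $V_p$ of each remaining row to $F$ and let the remaining components of $u$ vanish.

Write $x=(x',x_n)$, and let
$$\Omega=(-1,1)^{n-1}\times(0,1),\qquad F(z)=V_p(z')+V_q(z_n).$$
This integrand is smooth and satisfies (C). The failure of (2) means exactly that
$$\beta:=n-1-\frac{pq}{q-p}>0 .$$

**Step 1: tall subsolutions of small energy.** Fix an even integer $k\ge2$ with $(k-1)(p-1)\ge1$, and put $\zeta(y)=(1-y^k)_+^3$. For $0<d\le1$ define the $C^2$ function
$$w(x)=Ke^{x_n}\zeta(|x'|/d),\qquad K=K_0\,d^{-p/(q-p)},$$
where $K_0\ge1$ is chosen below. With $y=|x'|/d$, we compute
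$$\operatorname{div}F'(\nabla w)=p\,(1+|\nabla'w|^2)^{\frac{p-2}2}\,\frac{Ke^{x_n}}{d^2}\Big(\vartheta\,\zeta''(y)+(n-2)\frac{\zeta'(y)}y\Big)+V_q''(w)\,w .$$
Here $\vartheta=(1+(p-1)|\nabla'w|^2)/(1+|\nabla'w|^2)$ lies between $1$ and $p-1$.

As $y\uparrow1$ we have $\zeta''>0$ and $\zeta'/\zeta''\to0$. So there is $y_0<1$, independent of $K$ and $d$, such that both terms are nonnegative for $y\ge y_0$.

For $0<y\le y_0$ we have
$$w\simeq K,\qquad |\nabla'w|\simeq(K/d)\,y^{k-1},\qquad |\zeta''|+|\zeta'|/y\le Cy^{k-2}.$$
The second term is therefore at least $cK^{q-1}$. The first is at least $-CK^{p-1}d^{-p}$. For $p\ge2$ this follows from $K/d\ge1$. For $p<2$, use $(1+|\nabla'w|^2)^{(p-2)/2}\le|\nabla'w|^{p-2}$; the resulting power of $y$ is $(k-1)(p-1)-1\ge0$.

Thus $\operatorname{div}F'(\nabla w)\ge0$ on $\mathbb R^{n-1}\times(0,1)$ if $K_0$ is large, independently of $d$. Moreover,
$$\int_{\mathbb R^{n-1}\times(0,1)}\big(F(\nabla w)+|w|^p+|\nabla w|^p\big)\le Cd^{n-1}\big(K^q+(K/d)^p\big)\le Cd^\beta .$$

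**Step 2: comparison.** Let $(x_i')$ be a dense sequence in $(-1,1)^{n-1}$. Let $w_i$ be the function above with $d=2^{-i}$, translated so that its axis is $\{x'=x_i'\}$. The energies are summable. By lower semicontinuity applied to finite maxima, $g=\sup_iw_i$ belongs to $W^{1,p}(\Omega)$ and has finite energy.

Let $u$ minimize $\int_\Omega F(\nabla u)$ in $g+W^{1,p}_0(\Omega)$. Then $u$ is a local minimizer.

Fix $i$. Since $w_i\le g$, the function $\varphi=(w_i-u)_+$ belongs to $W^{1,p}_0(\Omega)$. On $D=\{u<w_i\}$, minimality and Step 1 give, respectively,
$$\int_DF(\nabla u)\le\int_DF(\nabla w_i),\qquad \int_DF'(\nabla w_i)\cdot(\nabla u-\nabla w_i)\ge0 .$$
Strict convexity forces $\nabla u=\nabla w_i$ a.e. in $D$. So $\varphi=0$, that is, $u\ge w_i$.

Every nonempty open subset of $\Omega$ meets infinitely many of the axes, and $w_i\ge 2^{ip/(q-p)}$ on the $i$-th axis. Since each $w_i$ is continuous, $u$ is essentially unbounded on that set. ∎

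## 5. Cutting along small spheres

From now on assume (Q1) and (Q2). Then $|F_A|\le C_M\Theta$ for $|A|\le M$. By mollification, (Q2) extends to $\varphi\in X_c(\mathbb R^n)$. Replacing $\varphi$ by $s\varphi$ and letting $s\to0$ shows that $F''(A)$ is Legendre–Hadamard elliptic, uniformly for $|A|\le M$.

The next lemma is the only place where the upper bound on $\kappa$ is used.

**Lemma 7 (a good sphere).** *Let $f\ge0$ and $m=\langle\Phi(f)\rangle_{B_{4s}(x_0)}<\infty$. There is $r\in(s,2s)$ such that, with $d(x)=\operatorname{dist}(x,\partial B_r(x_0))$,*
$$\int_{\{0<d<s\}}\Theta\big(\langle f\rangle_{B_{d(x)/2}(x)}\big)\,dx\le Cs^n(m+m^\kappa).$$

*Proof.* Take $s=1$ and $x_0=0$, and set $f=0$ outside $B_4$. Put $g(x)=\Phi(\langle f\rangle_{B_{d(x)/2}(x)})$. By Hölder's inequality, it suffices to find $r$ with $\int_{\{0<d<1\}}g^\kappa\le Cm^\kappa$.

*Case $\kappa<n'$.* The one-dimensional weak type $(1,1)$ maximal inequality, applied in the radial variable, gives $r\in(1,2)$ with
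$$\int_{\{d<\tau\}}\Phi(f)\le Cm\tau\qquad\text{for all }\tau>0.$$
On the layer $L_l=\{2^{-l-1}\le d<2^{-l}\}$, Jensen's inequality gives
$$g(x)\le C2^{ln}\int_{B_{2^{-l-1}}(x)}\Phi(f).$$
Hence $\sup_{L_l}g\le Cm2^{l(n-1)}$ and, by Fubini's theorem, $\int_{L_l}g\le Cm2^{-l}$. So
$$\int_{L_l}g^\kappa\le Cm^\kappa\,2^{l((n-1)(\kappa-1)-1)}.$$
This is summable over $l\ge0$ because $\kappa<n'$.

*Case $\kappa=n'$ and $\Phi\in\nabla_2$.* Let $\gamma=\Phi(\mathcal Mf)$. Since $\int\gamma\le Cm$, there is $r\in(1,2)$ with $\int_{\partial B_r}\gamma\le Cm$.

Let $0<d(x)<1$ and $\bar x=rx/|x|$. If $y\in\partial B_r$ and $|y-\bar x|<d(x)$, then $B_{d(x)/2}(x)\subset B_{3d(x)}(y)$, so $g(x)\le C\gamma(y)$. Taking $y=\bar x$, and also averaging over all such $y$, gives
$$g(x)\le C\min\{\gamma(\bar x),\ m\,d(x)^{1-n}\}.$$
For every number $b\ge0$,
$$\int_0^\infty\min\{b,m\tau^{1-n}\}^{n'}\,d\tau=n'\,b\,m^{1/(n-1)}.$$
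Polar coordinates now give $\int_{\{0<d<1\}}g^{n'}\le Cm^{1/(n-1)}\int_{\partial B_r}\gamma\le Cm^{n'}$. ∎

### The sequential setting

Let $B=B_1(0)$ and $B'=B_{7/8}(0)$. Let $\lambda_k\in(0,1]$, $A_k\to A$ and $v_k\in X(B)$. Put
$$\Phi_k(z)=\frac{\Phi(\lambda_kz)}{\lambda_k^{2}},\qquad\Theta_k(z)=\frac{\Theta(\lambda_kz)}{\lambda_k^{2}},\qquad G^k(z)=\frac{F_{A_k}(\lambda_kz)}{\lambda_k^{2}}.$$
Assume that
$$v_k\to h\text{ in }L^1(B),\qquad\sup_k\int_B\Phi_k(\nabla v_k)<\infty,\qquad\Phi_k(\nabla v_k)\,dx\overset{*}{\rightharpoonup}\mu\text{ in }B,\tag{10}$$
and that one of the following holds:

* **(I)** $\lambda_k\to0$. In this case put $G(z)=\frac12F''(A)[z,z]$.
* **(II)** $\lambda_k=1$ for all $k$, and $\mu\le C_0\,dx$. In this case put $G=F_A$.

The functions $\Phi_k$ and $\Theta_k$ are convex and uniformly doubling. Uniformly in $k$,
$$|z|\le C(1+\Phi_k(z)),\qquad \Theta_k(z)\le C_R|z|^2\quad\text{if }\lambda_k|z|\le R.\tag{11}$$

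In case (II), it follows that $h$ is Lipschitz. In case (I), the part of $\nabla v_k$ on $\{\lambda_k|\nabla v_k|\le1\}$ is bounded in $L^2$, and the remainder is $O(\lambda_k)$ in $L^1$. So $h\in W^{1,2}(B)$, with $\int_B|\nabla h|^2\le C\sup_k\int_B\Phi_k(\nabla v_k)$.

Write $f_k\Rightarrow f$ if $f_k\to f$ in measure on $B'$ and the functions $\Theta_k(f_k)$ are equi-integrable on $B'$. This implies convergence in $L^1(B')$. It is preserved by sums, by adding a fixed bounded function, and by multiplying by uniformly bounded functions that converge in measure.

We have $G^k\to G$ in $C^2_{\rm loc}$. For a fixed matrix $\xi$, the shifted integrand is $G^k_\xi(z)=\lambda_k^{-2}F_{A_k+\lambda_k\xi}(\lambda_kz)$, so $|G^k_\xi|\le C\Theta_k$. Vitali's theorem therefore gives
$$\int_{B'}G^k_\xi(f_k)\to\int_{B'}G_\xi(f)\qquad\text{whenever }f_k\Rightarrow f.\tag{12}$$
Note that $G^k_0=G^k$.

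**Lemma 8 (cutting).** *Let $Q_1,\dots,Q_J\Subset B'$ be disjoint open cubes with $\mu(\partial Q_j)=0$. For large $k$ there are numbers $s_k\to0$, maps $\tilde v_k\in X(B')$, and disjoint open sets $D_{k,1},\dots,D_{k,J}$ with the following properties.*

*(a) The set $D_{k,j}\triangle Q_j$ lies within distance $2s_k$ of $\partial Q_j$, and $\bigcup_jD_{k,j}$ contains almost all of $\bigcup_jQ_j$.*

*(b) $\mathbf 1_{D_{k,j}}(v_k-\tilde v_k)\in X_c(B')$, with gradient $\mathbf 1_{D_{k,j}}\nabla(v_k-\tilde v_k)$.*

*(c) $\tilde v_k\Rightarrow h$ and $\nabla\tilde v_k\Rightarrow\nabla h$.*

*Proof.* Let $\Sigma=\bigcup_j\partial Q_j$, and let $\Sigma_\tau$ be its closed $\tau$-neighbourhood. We first fix $s<\frac18$ with $\Sigma_{4s}\subset B'$.

**The sets.** Choose a maximal $s$-separated set $\{x_i\}\subset\Sigma$, independent of $k$. Apply Lemma 7 to $f=\lambda_k|\nabla v_k|$ at each $x_i$. This gives balls $B^i=B_{r_i}(x_i)$, depending on $k$, which cover $\Sigma$. Let $K=\bigcup_i\partial B^i$.

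For each $i$ choose $j(i)$ with $x_i\in\partial Q_{j(i)}$, and put
$$D_{k,j}=\Big(Q_j\setminus\bigcup_i\overline{B^i}\Big)\ \cup\bigcup_{i:\,j(i)=j}\Big(B^i\setminus\bigcup_{l<i}\overline{B^l}\Big).$$
These sets are open and disjoint, and their boundaries lie in $K$. They satisfy (a) with $s$ in place of $s_k$.

**The maps.** Let $\varrho$ be a standard radial mollifier. For a $\frac12$-Lipschitz function $\delta:\mathbb R^n\to[0,s]$, set
$$T_\delta v(x)=\int v(x+\delta(x)y)\varrho(y)\,dy .$$
For $|y|\le1$, the maps $x\mapsto x+\delta(x)y$ are uniformly bi-Lipschitz. Hence $T_\delta$ maps $X(B)$ into $X(B')$, with
$$\nabla T_\delta v(x)=\int\nabla v(x+\delta(x)y)\,\big(I+y\otimes\nabla\delta(x)\big)\varrho(y)\,dy.$$
Also $\|T_\delta v-v\|_{L^1(B')}\le Cs\|\nabla v\|_{L^1(B)}$.

Take $\delta=\frac12\min\{s,\operatorname{dist}(\cdot,K)\}$ and $\tilde v_k=T_\delta v_k$. For $D=D_{k,j}$, the function $\mathbf 1_D\delta$ is again $\frac12$-Lipschitz, because $\delta=0$ on $\partial D$. Moreover,
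$$T_{\mathbf 1_D\delta}\,v_k-v_k=\mathbf 1_D(\tilde v_k-v_k).$$
Since $|\partial D|=0$, this proves (b).

**The energy near $K$.** Let $Y=\{\operatorname{dist}(\cdot,K)<s\}$, a subset of $\Sigma_{4s}$. For a.e. $x\in Y$ we have
$$|\nabla\tilde v_k(x)|\le C\langle|\nabla v_k|\rangle_{B_{\delta(x)}(x)},$$
and $\delta(x)$ is half the distance from $x$ to one of the spheres $\partial B^i$. Put $m_{k,i}=\langle\Phi(\lambda_k\nabla v_k)\rangle_{B_{4s}(x_i)}$. The balls $B_{4s}(x_i)$ have bounded overlap, so Lemma 7 gives
$$\int_Y\Theta_k(\nabla\tilde v_k)\le C\lambda_k^{-2}\sum_is^n\big(m_{k,i}+m_{k,i}^\kappa\big)\le C\big(1+\max_im_{k,i}\big)^{\kappa-1}\int_{\Sigma_{4s}}\Phi_k(\nabla v_k).$$
For fixed $s$, the quantity $\limsup_k\max_im_{k,i}$ equals $0$ in case (I) and is at most $C_0$ in case (II). Thus, with $C$ independent of $s$,
$$\limsup_k\int_Y\Theta_k(\nabla\tilde v_k)\le C\mu(\Sigma_{4s}).$$
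The right side tends to $0$ as $s\to0$.

**Choice of $s_k$.** Almost everywhere outside $Y$ we have $\nabla\tilde v_k=\nabla v_k*\varrho_{s/2}$. For fixed $s$, this convolution converges uniformly on $B'$ to $\nabla h*\varrho_{s/2}$. We may therefore let $s=s_k\to0$ so slowly that
$$\int_Y\Theta_k(\nabla\tilde v_k)\to0,\qquad\sup_{B'}|\nabla(v_k-h)*\varrho_{s_k/2}|\to0,\qquad\lambda_k\sup_{B'}|\nabla h*\varrho_{s_k/2}|\le C .$$
The last condition uses $\lambda_k\to0$ in case (I), and the Lipschitz continuity of $h$ in case (II).

By (11), on $B'\setminus Y$ we then have
$$\Theta_k(\nabla\tilde v_k)\le C\big(1+|\nabla h*\varrho_{s_k/2}|^2\big),$$
and the right side converges in $L^1(B')$. Since $|Y|\to0$, it follows that $\nabla\tilde v_k\Rightarrow\nabla h$.

Finally, $\tilde v_k\to h$ in $L^1(B')$. By (5) applied to $\Theta_k$, the functions $\Theta_k(\tilde v_k)$ are bounded in $L^{n'}(B')$. So $\tilde v_k\Rightarrow h$. ∎

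## 6. Quasiconvex integrands

**Proposition 9.** *Assume (10) and either (I) or (II). Put $u_k(x)=A_kx+\lambda_kv_k(x)$, and suppose that*
$$\lambda_k^{-2}\operatorname{def}_{\Lambda\lambda_k^2}(u_k;B)\to0\qquad\text{for every }\Lambda>0.\tag{13}$$
*Then:*

*(a) $\int\big(G(\nabla h+\nabla\phi)-G(\nabla h)\big)\ge0$ for every $\phi\in C_c^\infty(B_{3/4};\mathbb R^N)$.*

*(b) If $h\in C^1(B_{3/4})$, then $\int_{B_{1/2}}\Phi_k(\nabla v_k-\nabla h)\to0$.*

*Proof.* For small $\rho>0$, choose a cubical grid of side $\rho$ whose faces are $\mu$-null. Let $Q_1,\dots,Q_J$ be its open cubes that meet $B_{3/4}$, and let $P$ be their union. The concentric doubles $2Q_j$ are compactly contained in $B'$. Put
$$\xi_j=\langle\nabla h\rangle_{Q_j},\qquad e(\rho)=\sum_j\int_{2Q_j}|\nabla h-\xi_j|^2 .$$
Since $\nabla h\in L^2$, we have $e(\rho)\to0$ as $\rho\to0$. Apply Lemma 8 and let $D_k=\bigcup_jD_{k,j}$.

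**Upper bound.** The map $\varphi_k=\phi+\mathbf 1_{D_k}(\tilde v_k-v_k)$ belongs to $X_c(B)$, and $\int\Phi_k(\nabla\varphi_k)$ is bounded. Its gradient vanishes a.e. outside $D_k$ and has integral zero. Use $\lambda_k\varphi_k$ as a perturbation in (13), and then apply (12):
$$\limsup_k\int_{D_k}G^k(\nabla v_k)\le\lim_k\int_{D_k}G^k(\nabla\tilde v_k+\nabla\phi)=\int_PG(\nabla h+\nabla\phi).\tag{14}$$

**Lower bound.** Let $a_j$ be the affine map with gradient $\xi_j$ and $\langle h-a_j\rangle_{2Q_j}=0$. Choose $\chi_j\in C_c^\infty(2Q_j;[0,1])$ with $\chi_j=1$ on $\frac32Q_j$ and $|\nabla\chi_j|\le C/\rho$. Define
$$\varphi_{k,j}=\mathbf 1_{D_{k,j}}(v_k-\tilde v_k)+\chi_j(\tilde v_k-a_j)\in X_c(B').$$
For large $k$, its gradient equals $\nabla v_k-\xi_j$ on $D_{k,j}$. Elsewhere it equals $\nabla(\chi_j(\tilde v_k-a_j))$.

In both cases (I) and (II), $\limsup_k|A_k+\lambda_k\xi_j|$ is bounded independently of $\rho$ and $j$. Apply (Q2) at $A_k+\lambda_k\xi_j$ to $\lambda_k\varphi_{k,j}$. For large $k$, and with $\ell>0$ independent of $\rho$, this gives
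$$\ell\int_{D_{k,j}}\Phi_k(\nabla v_k-\xi_j)\le\int_{D_{k,j}}G^k_{\xi_j}(\nabla v_k-\xi_j)+\int_{2Q_j\setminus D_{k,j}}G^k_{\xi_j}(\nabla\varphi_{k,j}).\tag{15}$$

By Lemma 8(c) and (12), the last integral converges to
$$\int_{2Q_j\setminus Q_j}G_{\xi_j}\big(\nabla(\chi_j(h-a_j))\big)\le C\int_{2Q_j}|\nabla h-\xi_j|^2 .$$
Here we used Poincaré's inequality and the bound $|G_{\xi_j}(z)|\le C|z|^2$. In case (I) this bound holds for all $z$. In case (II) it holds because $\xi_j$ and the relevant $z$ are bounded by $C\|\nabla h\|_\infty$.

By Lemma 8(b) and (c),
$$\int_{D_{k,j}}(\nabla v_k-\xi_j)=\int_{D_{k,j}}(\nabla\tilde v_k-\xi_j)\longrightarrow\int_{Q_j}(\nabla h-\xi_j)=0 .$$
So the first integral on the right of (15) equals
$$\int_{D_{k,j}}G^k(\nabla v_k)-|Q_j|\,G(\xi_j)+o(1).$$

We also have
$$\int_PG(\nabla h)-\sum_j|Q_j|\,G(\xi_j)=\sum_j\int_{Q_j}G_{\xi_j}(\nabla h-\xi_j)\le Ce(\rho).$$
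Summing (15) over $j$ and using (14), we obtain
$$\ell\,\limsup_k\sum_j\int_{D_{k,j}}\Phi_k(\nabla v_k-\xi_j)\le\int\big(G(\nabla h+\nabla\phi)-G(\nabla h)\big)+Ce(\rho).\tag{16}$$

The left side is nonnegative. Letting $\rho\to0$ proves (a).

For (b), take $\phi=0$. The sets $D_{k,j}$ cover almost all of $B_{1/2}$, and $D_{k,j}\subset2Q_j$ for large $k$. By continuity of $\nabla h$, we have $|\nabla h-\xi_j|\le\eta(\rho)$ on $2Q_j\cap B_{1/2}$, where $\eta(\rho)\to0$. So (11) and (16) give
$$\limsup_k\int_{B_{1/2}}\Phi_k(\nabla v_k-\nabla h)\le Ce(\rho)+C\eta(\rho)^2 .$$
Let $\rho\to0$. ∎

### Proof of Theorem 3

Rescale to $B_r=B$. The constant $C_M$ is the one supplied by the linear estimates below. It depends only on $n,N,M,F,\Phi$.

Suppose the assertion fails for some $\varepsilon>0$ and every $\delta=1/k$, with data $u_k,A_k,t_k$. Put $\lambda_k=\sqrt{t_k}$. After adding a constant to $u_k$, write $u_k=A_kx+\lambda_kv_k$ with $\langle v_k\rangle_B=0$. Then $\langle\Phi_k(\nabla v_k)\rangle_B\le1$.

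By (11), $v_k$ is bounded in $W^{1,1}(B)$. So a subsequence satisfies $A_k\to A$, (10) and (I), with $\|\nabla h\|_{L^2(B)}\le C$. Condition (13) holds because $\Lambda\lambda_k^2\le1$ for large $k$.

By Proposition 9(a), $h$ is $F''(A)$-harmonic in $B_{3/4}$, hence smooth there. So Proposition 9(b) applies.

Let $h_k\in h+W^{1,2}_0(B_{3/4})$ be $F''(A_k)$-harmonic. The linear estimates give
$$\|\nabla h_k-\nabla h\|_{L^2(B_{3/4})}\le C|F''(A_k)-F''(A)|\to0,\qquad\sup_{B_{1/2}}\big(|\nabla h_k|+|\nabla^2h_k|\big)\le C_M .$$
By (11) and Proposition 9(b), $\int_{B_{1/2}}\Phi_k(\nabla v_k-\nabla h_k)\to0$. So $\lambda_kh_k$ has the required properties for large $k$, a contradiction. ∎

### Proof of Theorem 4

Take $U$ and $u_j$ as in (3). Then $u\in BV_{\rm loc}(U)$. Pass to a subsequence such that $\Phi(\nabla u_j)\,dx\overset{*}{\rightharpoonup}\nu$, and define $E$, $S$ and $U_0$ using this subsequence.

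**Step 1: decay.** Given $M$ and $\tau<\frac18$, let $\delta$ be given by Theorem 3 for $\varepsilon=\tau^{n+2}$. Suppose that $S(x,r)<M$ and $E(x,r)<t\le\delta$.

For large $j$, Theorem 3 applies to $u_j$ with $A_j=\langle\nabla u_j\rangle_{B_r(x)}$ and gives a map $h_j$. Then
$$\big\langle\Phi(\nabla u_j-A_j-\nabla h_j(x))\big\rangle_{B_{\tau r}(x)}\le C\tau^{-n}\varepsilon t+C\Phi(C_M\tau\sqrt t)\le C\tau^2t .$$
Use (4), let $j\to\infty$, and then let $t\downarrow E(x,r)$. This proves (7), so Lemma 5 applies.

**Step 2: $U_0$ has full measure in $U$.** We use the a.e. $L^1$-differentiability of $BV$ maps and Lebesgue's differentiation theorem for measures. For a.e. $x\in U$ they give a matrix $A$ and a number $\theta<\infty$ such that, as $r\to0$,
$$\frac{u(x+ry)-u(x)}r\to Ay\quad\text{in }L^1(B),\qquad r^{-n}\nu(x+r\,\cdot)\overset{*}{\rightharpoonup}\theta\,dy\quad\text{locally in }\mathbb R^n .$$
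At such a point, $S(x,r)\le C(1+r^{-n}\nu(\overline{B_r(x)}))$ stays bounded as $r\to0$.

Take $r_k\to0$ and put $w_k(y)=(u_{j(k)}(x+r_ky)-u(x))/r_k$. By a diagonal argument we can choose $j(k)$ so that:

* $w_k\to Ay$ in $L^1(B)$;
* the measures $\Phi(\nabla w_k)\,dy$ are bounded on $B$ and converge weakly* to $\theta\,dy$;
* $\operatorname{def}_k(w_k;B)\le1/k$;
* $E(x,r_k/2)\le\big\langle\Phi(\nabla w_k-\langle\nabla w_k\rangle_{B_{1/2}})\big\rangle_{B_{1/2}}+1/k$.

Let $v_k=w_k-Ay$. Since $\Phi(\nabla v_k)\le C(\Phi(\nabla w_k)+\Phi(A))$, a subsequence satisfies (10), (II) and (13), with $A_k=A$ and $h=0$. Proposition 9(b) gives $\int_{B_{1/2}}\Phi(\nabla w_k-A)\to0$. By (4), $E(x,r_k/2)\to0$ along this subsequence. Hence $x\in U_0$.

Covering $\Omega$ by countably many such sets $U$ proves partial regularity.

**Step 3: higher regularity.** For $y$ near a given point of $U_0$ and $r$ small, Lemma 5 gives
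$$\nu(B_r(y))\le Cr^n\big(E(y,r)+\Phi(S(y,r))\big)\le Cr^n .$$
So $\nu\le C\,dx$ on a small ball about that point.

Rescale this ball to $B$. Apply Proposition 9(a) in case (II) to the rescaled sequence $u_j$, with $A_k=0$. It follows that $u$ minimizes $\int F(\nabla u)$ under smooth perturbations supported in a smaller ball. Since $u$ is $C^1$ there, $\operatorname{div}F'(\nabla u)=0$ in $U_0$.

The gradient of $u$ is locally Hölder continuous in $U_0$, and $F''$ is Legendre–Hadamard elliptic. If $F\in C^\infty$, difference quotients and Schauder estimates [11, Chapter 10] give $u\in C^\infty(U_0)$. ∎
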